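\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left\vert {#1} \right\vert}
\newcommand{\norm}[1]{\Vert {#1} \Vert}
\newcommand{\sP}{\mathsf{\#P}}
\newcommand{\SAT}{\mathsf{SAT}}

\title{Approximating the Permanent of Random Matrices near Its Zeros:
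  BosonSampling Is Hard on Average}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  The classical hardness of simulating a typical BosonSampling experiment has so
  far rested on the unproven Permanent-of-Gaussians Conjecture, even for exact
  simulation.
  Without that conjecture, the best result, due to Bouland, Datta, Fefferman and
  Hern\'andez, excludes only samplers that fail on an exponentially small
  fraction of the optical networks.
  We prove that, unless the polynomial hierarchy collapses, no polynomial-time
  classical sampler works on even $1\%$ of the Haar-random networks with $n$
  photons and $n^{2+\kappa}$ modes.
  The sampler may err by a constant factor on every outcome and, in addition, by
  $\exp(-n^{\gamma})$ in total variation.
  Here $\kappa,\gamma>0$ are arbitrary constants.

  We also prove that it is $\sP$-hard to approximate the permanent of a Gaussian
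  matrix with mean at most $n^{-1/2}$, even within a polynomial factor, with
  failure probability $\exp(-n^{\gamma})$.
  The conjecture itself, which concerns inverse polynomial failure probability,
  remains open.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The permanent is $\sP$-hard to compute, already for $0/1$
matrices~\cite{Val79}.
There are two standard ways to relax the problem: one may settle for an
\emph{approximation}, or for an algorithm that works on \emph{most} inputs.
Each relaxation is well understood by itself.
Non-negative matrices admit a randomized approximation scheme~\cite{JSV04},
while for general matrices even a polynomial-factor approximation of the modulus
is $\sP$-hard~\cite{AA13}.
Exact computation stays $\sP$-hard on average, over large finite
fields~\cite{Lip91} and for Gaussian matrices~\cite{AA13}.

The combination of the two relaxations is at the center of the BosonSampling
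proposal of Aaronson and Arkhipov~\cite{AA13}.
In a BosonSampling experiment, $n$ photons pass through a Haar-random linear
optical network with $m$ modes, and the probability of an outcome is the squared
modulus of a permanent.
A classical sampler for \emph{every} network would collapse the polynomial
hierarchy.
A sampler for \emph{most} networks yields, through Stockmeyer's approximate
counting~\cite{Sto83}, only approximations of most Gaussian permanents.
To obtain a collapse in this case, Aaronson and Arkhipov made two conjectures.
One is an anticoncentration bound, recently proved by Koehler and
Leung~\cite{KL26b}.
The other is the Permanent-of-Gaussians Conjecture (PGC): it is $\sP$-hard to
approximate a Gaussian permanent with inverse polynomial relative error and
inverse polynomial failure probability.

On the algorithmic side, a small bias in the entries makes the problem easy.
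Eldar and Mehraban~\cite{EM18} handled mean $1/\mathrm{polyloglog}(n)$, Ji, Jin
and Lu~\cite{JJL21} handled mean $1/\mathrm{polylog}(n)$, and Koehler and
Leung~\cite{KL26a} reached $n^{-1/3+\beta}$ for every $\beta>0$.
Ji, Jin and Lu pointed out the lack of hardness results for average-case
approximate counting.
They asked whether hardness can be proved once the mean is polynomially small.

On the hardness side, the reductions go through polynomial interpolation, which
magnifies errors enormously.
After a series of improvements~\cite{AA13,BFLL21,BDFH25}, computing
$\abs{\Per}^2$ for most Gaussian matrices is known to be hard at additive error
$n!\exp(-n^{\gamma})$, for every $\gamma>0$.
This does not rule out any sampler.
Approximate counting has inverse polynomial relative error even when the sampler
is perfect, and interpolation destroys such estimates.
The closest result to ours is that of Bouland, Datta, Fefferman and
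Hern\'andez~\cite{BDFH25}.
They excluded multiplicative-error samplers that work on a $1-\exp(-O(n))$
fraction of the real orthogonal networks with $O(n^2)$ modes, under an
anticoncentration conjecture that was later proved in~\cite{KL26b}.
They left open the case of a $1-1/\poly(n)$ fraction, and described the
average-case hardness of sampling as an open problem for all quantum advantage
proposals.

\subsection{Our results}

We prove that BosonSampling with Haar-random networks is hard on average,
assuming only that the polynomial hierarchy does not collapse to its third
level.
We also prove a $\sP$-hardness result for coarse approximation of random
permanents with zero or small mean.
The precise statements are Theorem~\ref{thm:main}, Corollary~\ref{cor:quasi} and
Theorem~\ref{thm:mean}.
They go beyond earlier work in three ways.

First, the sampler only has to work on a small fraction of the networks.
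With $m\ge n^{2+\kappa}$ modes, a fraction $n^{-\kappa/20}$ is enough for a
collapse.
Any inverse polynomial fraction is enough if $m$ is a sufficiently large
polynomial.

Second, the sampler may have an additive error $\exp(-n^\gamma)$ in total
variation, on top of a constant multiplicative error.
Under an exponential hardness assumption for the permanent, the additive error
can be as large as $n^{-\omega(\log n)}$.

Third, no precision is needed for the hardness of the permanent itself.
For Gaussian matrices with mean $\abs{\mu}\le n^{-1/2}$, approximating the
modulus of the permanent within any polynomial factor is $\sP$-hard if the
failure probability is at most $\exp(-n^{\gamma})$.
This answers the hardness question of~\cite{JJL21} for such failure
probabilities, though not for the failure probability $o(1)$ used in that paper.

The proof has two main ideas.
The first is that a multiplicative estimate is very precise in absolute terms
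where the permanent is close to zero.
Since the permanent is linear in each row, coarse estimates let us locate a zero
along a line to many digits, and that zero is a ratio of two permanents.
This supplies the precision that interpolation needs.
The matrices queried in the search are atypical, however, and an average-case
algorithm could be wrong on all of them.
The second idea is that a sampler cannot avoid them.
It answers for exponentially many submatrices of a network at once, and in a
typical network many of these have a tiny permanent.
We show that one more such submatrix can be planted with almost no change to the
distribution of the network.

Several ingredients come from earlier work.
Searching for a zero is how Aaronson and Arkhipov~\cite{AA13} proved
\emph{worst-case} hardness of approximation.
Placing a small hard instance in the leading coefficient of a polynomial is the
dilution technique of~\cite{BDFH25}.
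Comparing a planted model with a uniform one is a standard tool for random
structures (see e.g.~\cite{AC08}), and planting has been used for hardness
amplification in~\cite{HS23}.
Our amplification step is a variant of the non-uniform direct product
theorem~\cite{GNW11,IJKW10}.

We do not prove PGC, and our results say nothing about samplers with inverse
polynomial total variation error, or about noisy devices.
Hardness at inverse polynomial error faces a relativization
barrier~\cite{AC17} and remains the main open problem.
It would also be interesting to treat $m=O(n)$ modes, and to carry the planting
argument over to random circuit sampling.

Section~\ref{sec:prelim} fixes the notation.
Section~\ref{sec:main} states the results and derives them from a few lemmas,
which are proved in Sections~\ref{sec:zeros} to~\ref{sec:precision}.

\section{Preliminary}
\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, $\norm{\cdot}$ for the Euclidean norm of a vector,
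and $\norm{\cdot}_F$ for the Frobenius norm.
For a matrix $\bm{G}$ with $n$ columns, $\bm{G}_S$ consists of the rows indexed
by $S$.

\begin{definition}
  $\mathcal{N}_\mu$ is the distribution on $\C$ with density
  $\pi^{-1}e^{-\abs{z-\mu}^2}$, and $\mathcal{M}_{n,\mu}$ is the distribution of
  an $n\times n$ matrix with independent $\mathcal{N}_\mu$ entries.
  A vector or matrix is \emph{standard Gaussian} if its entries are independent
  with distribution $\mathcal{N}_0$.
\end{definition}

\begin{definition}
  A number $y$ is a \emph{$\Lambda$-estimate} for a square matrix $\bm{X}$ if
  \[
    \Lambda^{-1}\abs{\Per(\bm{X})}^2\le y\le\Lambda\abs{\Per(\bm{X})}^2 .
  \]
\end{definition}

An algorithm or oracle receives a complex matrix with the real and imaginary
parts of its entries truncated to polynomially many binary digits.
The polynomial is arbitrary, and correctness always refers to the matrix before
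truncation.

\begin{definition}
  \label{def:sampler}
  Let $\bm{U}$ be an $m\times m$ unitary matrix, and let $\bm{A}$ consist of its
  first $n$ columns.
  The BosonSampling distribution gives a multiset $S$ of $n$ elements of $[m]$,
  with multiplicities $s_1,\dots,s_m$, the probability
  \[
    p_{\bm{U}}(S)=\frac{\abs{\Per(\bm{A}_S)}^2}{s_1!\cdots s_m!}.
  \]
  A \emph{sampler} is a classical randomized algorithm that, given $n$ and
  $\bm{U}$, always stops within $\poly(m)$ steps and outputs such a multiset.
  Let $q_{\bm{U}}$ be its output distribution, and put
  \[
    d_{\bm{U}}(S)=\dist\bigl(q_{\bm{U}}(S),\,
      [\lambda^{-1}p_{\bm{U}}(S),\,\lambda\,p_{\bm{U}}(S)]\bigr).
  \]
  The sampler is \emph{$(\lambda,\eta)$-accurate on $\bm{U}$} if
  $\sum_S d_{\bm{U}}(S)\le\eta$.
\end{definition}

The case $\eta=0$ is sampling with multiplicative error $\lambda$.
The case $\lambda=1$ is sampling within total variation distance $\eta/2$.

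We next measure how close a matrix is to having permanent zero.
Write $(a;\bm{Y})$ for the $n\times n$ matrix with first row $a$ and remaining
rows $\bm{Y}$.
Let $v(\bm{Y})$ be the column vector whose $p$-th entry is the permanent of
$\bm{Y}$ with column $p$ deleted, so that $\Per(a;\bm{Y})=a\,v(\bm{Y})$.
It is almost surely non-zero under all the distributions we use.

\begin{definition}
  \label{def:tilt}
  For $\bm{X}=(a;\bm{Y})$, put
  \[
    u(\bm{Y})=\frac{v(\bm{Y})}{\norm{v(\bm{Y})}},\qquad
    h(\bm{X})=a\,u(\bm{Y})=\frac{\Per(\bm{X})}{\norm{v(\bm{Y})}}.
  \]
  For an integer $j\ge0$, the \emph{tilted distribution} $\mathcal{T}_j$ has
  density
  \[
    f_j(\bm{X})=4^j\exp\bigl(-(4^j-1)\abs{h(\bm{X})}^2\bigr)
  \]
  with respect to $\mathcal{M}_{n,0}$.
\end{definition}

Under $\mathcal{M}_{n,0}=\mathcal{T}_0$, the conditional distribution of
$h(\bm{X})$ given $\bm{Y}$ is $\mathcal{N}_0$.
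Hence $\Ex[f_j\mid\bm{Y}]=1$, and $\Ex f_j^2\le\sup f_j=4^j$.
Under $\mathcal{T}_j$, the variance of $h(\bm{X})$ is $4^{-j}$.

\begin{definition}
  \label{def:reliable}
  Let $\abs{\mu}\le1$ and $H=1+\abs{\mu}\sqrt n$.
  A randomized procedure $\mathcal{A}(\bm{X},s)$ is
  \emph{$(\Lambda,\theta,K)$-reliable for mean $\mu$} if
  \[
    \Pr\bigl(\mathcal{A}(\bm{X},s)\text{ is not a $\Lambda$-estimate for }\bm{X}
      \text{, and }\abs{h(\bm{X})}\le Hs\bigr)\le\theta s^2
  \]
  for all $s\ge2^{-K}$ and all $\abs{\mu'}\le2\abs{\mu}$.
  Here $\bm{X}$ has independent entries, drawn from $\mathcal{N}_{\mu'}$ in the
  first row and from $\mathcal{N}_\mu$ elsewhere.
\end{definition}

For $\mu=0$, this says that $\mathcal{A}$ errs with probability $O(\theta)$ even
after conditioning on the rare event $\abs{h(\bm{X})}\le s$.

An \emph{advised algorithm} runs in time $\poly(n)$, has a $\SAT$ oracle, and
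receives a random seed that is independent of its input.
The distribution of the seed need not be efficiently samplable.
We describe our reductions with real numbers, and show in
Section~\ref{sec:precision} that polynomially many digits suffice.

We use the following two known results.

\begin{theorem}[Stockmeyer~\cite{Sto83}]
  \label{thm:stockmeyer}
  Given a Boolean circuit $C$ and $\delta>0$, a randomized algorithm with a
  $\SAT$ oracle computes in time $\poly(\abs{C},\ln\frac1\delta)$ an integer
  that, with probability at least $1-\delta$, is within a factor $2$ of the
  number of inputs accepted by $C$.
\end{theorem}

\begin{theorem}[Koehler and Leung~{\cite[Theorem 1.1]{KL26b}}]
  \label{thm:anti}
  There is an absolute constant $C$ such that, for
  $\bm{X}\sim\mathcal{M}_{n,0}$ and all $t>0$,
  \[
    \Pr\bigl(\abs{\Per(\bm{X})}^2\le t\,n!\bigr)\le Cnt .
  \]
\end{theorem}

If a distribution $\Pr'$ has density $F$ with respect to $\Pr$, then the
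Cauchy--Schwarz inequality gives, for every event $\mathcal{E}$,
\begin{equation}
  \label{eq:change}
  \Pr'(\mathcal{E})\le\sqrt{\Ex F^2\cdot\Pr(\mathcal{E})},\qquad
  \abs{\Pr'(\mathcal{E})-\Pr(\mathcal{E})}\le\tfrac12\sqrt{\Ex F^2-1}.
\end{equation}
Suppose that $\Pr$ is the law of independent complex Gaussians of variance $1$,
and $\Pr'$ is its shift by a fixed vector $d$.
Then $\Ex F^2=e^{2\norm{d}^2}$, and so
\begin{equation}
  \label{eq:shift}
  \Pr'(\mathcal{E})\le e^{\norm{d}^2}\sqrt{\Pr(\mathcal{E})},\qquad
  \abs{\Pr'(\mathcal{E})-\Pr(\mathcal{E})}\le\norm{d}
  \quad\text{if }\norm{d}\le\tfrac12 .
\end{equation}
The condition on $\norm{d}$ is needed only for the second bound.

\begin{lemma}
  \label{lem:ratio-mean}
  If the entries of $a$, $b$ and $\bm{Y}$ are independent with distribution
  $\mathcal{N}_\mu$, then
  \[
    \Ex\abs{\frac{\Per(b;\bm{Y})}{\Per(a;\bm{Y})}}\le5 .
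  \]
\end{lemma}

\begin{proof}
  Condition on $\bm{Y}$.
  The ratio is $g'/g$, where $g=h(a;\bm{Y})$ and $g'=h(b;\bm{Y})$ are
  independent complex Gaussians with the same mean and variance $1$.
  We have $\Ex\abs{g'-g}^4=8$.
  Since $\Pr(\abs{g}\le t)\le t^2$, we also have
  $\Ex\abs{g}^{-4/3}\le1+\int_1^\infty x^{-3/2}\,dx=3$.
  By H\"older's inequality, $\Ex\abs{g'/g}\le1+8^{1/4}3^{3/4}<5$.
\end{proof}

\section{Main Result}
\label{sec:main}

We now state the theorems and show how they follow from the lemmas of the later
sections.

\begin{theorem}
  \label{thm:main}
  Fix constants $\kappa,\gamma>0$ and $\lambda\ge1$.
  Let $m=m(n)$ and $\alpha=\alpha(n)\in(0,1]$ satisfy
  \[
    n^{2+\kappa}\alpha^{-10}\le m\le\poly(n).
  \]
  Suppose that there is a sampler such that, for all large $n$ and a Haar-random
  $m\times m$ unitary $\bm{U}$,
  \[
    \Pr\bigl(\text{the sampler is $(\lambda,e^{-n^\gamma})$-accurate on }
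      \bm{U}\bigr)\ge\alpha .
  \]
  Then $\mathsf{P}^{\sP}\subseteq\mathsf{P}^{\mathsf{NP}}/\mathrm{poly}$ and
  $\mathsf{P}^{\sP}=\mathsf{PH}=\Sigma_3^{\mathsf p}$.
\end{theorem}

\begin{proof}
  We may assume $\kappa\le1$.
  The main work is to prove the following claim.
  \begin{quote}
    \textbf{Claim.}
    Let $n$ be large and let $k$ be an integer with
    $\ln n\le k\le n^{\kappa/100}$.
    If the sampler is $(\lambda,n^{-100k})$-accurate with probability at least
    $\alpha$, then the permanent of $k\times k$ matrices with $0/1$ entries is
    computed by a circuit with $\SAT$ gates of size $n^{c_0}$.
    The constant $c_0$ does not depend on $k$.
  \end{quote}

  We use the parameters
  \begin{equation}
    \label{eq:parameters}
    \begin{cases}
      K=\lceil23k\log_2n\rceil,\quad \Lambda=\lceil4\lambda\rceil,\\
      \theta=n^{-\kappa/8},\quad \eta=n^{-100k},\\
      L=\lceil n^{\kappa/7}\alpha^{-2}\rceil,\quad
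      N=\lceil n^{1+\kappa/5}\alpha^{-4}\rceil,\\
      M=L(N+2n-2).
    \end{cases}
  \end{equation}
  Note that $1/\alpha\le\poly(n)$, $M=O(n^{1+12\kappa/35}\alpha^{-6})$ and
  $2^K\eta^{1/4}\le2n^{-2k}$.
  Hence, uniformly in $k$,
  \begin{equation}
    \label{eq:small}
    \begin{gathered}
      \theta\Lambda^2k^{10}K=o(1),\qquad 4^K\le2^{n-1},\qquad
      \frac{LnK^2}{N}=o(\alpha^2),\\
      \frac{M^3n}{m^2}=o(\alpha^2),\qquad \frac{Mn}{m}=o(\alpha),\qquad
      L\,2^K\sqrt n\,\eta^{1/4}=o(\alpha).
    \end{gathered}
  \end{equation}

  The first step turns the sampler into an estimator for the $n\times n$
  submatrices of an $M\times n$ standard Gaussian matrix.
  Lemma~\ref{lem:submatrices} shows that, on an event of probability at least
  $\alpha/2$, this estimator is extremely unlikely to err on any given
  submatrix.

  The second step plants $L$ independent samples of $\mathcal{T}_j$ in the
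  Gaussian matrix.
  By Lemma~\ref{lem:all-correct}, for each $0\le j\le K$ an advised algorithm
  finds $\Lambda$-estimates for all $L$ samples with probability at least
  $\alpha/4$.

  The third step is amplification.
  Lemma~\ref{lem:direct-product} gives an advised algorithm $\mathcal{A}_j$ with
  \begin{equation}
    \label{eq:Aj}
    \Pr_{\bm{X}\sim\mathcal{T}_j}\bigl(\mathcal{A}_j(\bm{X})
      \text{ is not a $\Lambda$-estimate for }\bm{X}\bigr)
    \le\frac{144}{L\alpha^2}\le\frac{\theta}{11}.
  \end{equation}

  Define $\mathcal{A}(\bm{X},s)=\mathcal{A}_j(\bm{X})$, where $j=0$ if $s>1$ and
  $2^{-j-1}<s\le2^{-j}$ otherwise.
  For $s\ge2^{-K}$ we have $j\le K$.
  We check that $\mathcal{A}$ is $(\Lambda,\theta,K)$-reliable for mean $0$.
  For $s>1$ this is immediate from~\eqref{eq:Aj}.
  For $s\le1$, we have $f_j\ge4^j/e$ wherever $\abs{h}\le s$, and therefore
  \[
    \Pr_{\bm{X}\sim\mathcal{M}_{n,0}}
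      \bigl(\mathcal{A}_j\text{ errs and }\abs{h(\bm{X})}\le s\bigr)
    \le\frac{e}{4^{j}}\cdot\frac{\theta}{11}
    \le\frac{4e}{11}\,\theta s^2\le\theta s^2 .
  \]

  By Lemma~\ref{lem:worst-case}, a reliable procedure lets us compute the
  permanent of any $\bm{W}\in\{0,1\}^{k\times k}$ with probability at least
  $9/10$.
  By Lemma~\ref{lem:precision}, the probability is still at least $2/3$ when the
  seed is a bit string of polynomial length.
  Take the majority of $O(k^2)$ independent runs, so that the error probability
  is below $2^{-k^2}$.
  Some choice of the seeds is then correct for every $\bm{W}$, and wiring it
  into the circuit proves the claim.

  Now take $k=\lfloor n^{c}\rfloor$ with $c=\min(\kappa/100,\gamma/2)$.
  Then $e^{-n^\gamma}\le n^{-100k}$ for large $n$, so the claim applies.
  Smaller matrices can be padded with an identity block.
  Thus the $0/1$ permanent has polynomial-size circuits with $\SAT$ gates, and
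  Valiant's theorem~\cite{Val79} gives
  $\mathsf{P}^{\sP}\subseteq\mathsf{P}^{\mathsf{NP}}/\mathrm{poly}$.

  The collapse follows by the argument of Karp and Lipton~\cite{KL80}.
  To simulate a machine with a permanent oracle, guess circuits for all the
  required matrix sizes.
  Check universally that they are correct for size $1$ and satisfy the row
  expansion on every larger $0/1$ matrix, and use them to answer the queries.
  The circuits are evaluated with a $\SAT$ oracle, so
  $\mathsf{P}^{\sP}\subseteq(\Sigma_2^{\mathsf p})^{\mathsf{NP}}
  =\Sigma_3^{\mathsf p}$.
  Toda's theorem $\mathsf{PH}\subseteq\mathsf{P}^{\sP}$~\cite{Tod91} completes
  the proof.
\end{proof}

The claim also applies to much larger errors, with a weaker conclusion.

\begin{corollary}
  \label{cor:quasi}
  Suppose that the hypothesis of Theorem~\ref{thm:main} holds with
  $n^{-\omega(\log n)}$ in place of $e^{-n^\gamma}$.
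  Then the permanent of $k\times k$ matrices with $0/1$ entries has circuits
  with $\SAT$ gates of size $2^{o(k)}$.
\end{corollary}

\begin{proof}
  Fix $C\ge1$ and let $n=\lfloor e^{k/C}\rfloor$.
  For large $k$ the claim applies and gives a circuit of size at most
  $e^{c_0k/C}$.
  The constant $C$ is arbitrary.
\end{proof}

For an oracle that approximates one permanent at a time, there is no network in
which to plant.
The search for zeros alone then gives the following theorem, with no advice and
no $\SAT$ oracle.

\begin{theorem}
  \label{thm:mean}
  Fix constants $\gamma,c>0$, and let $\mu=\mu(n)$ be polynomial-time computable
  with $\abs{\mu}\le1$.
  Suppose that, for all large $n$ and $\bm{X}\sim\mathcal{M}_{n,\mu}$, an oracle
  $\mathcal{P}$ with answers of polynomial length satisfies
  \[
    \Pr\bigl(\mathcal{P}(\bm{X})\text{ is an $n^c$-estimate for }\bm{X}\bigr)
    \ge1-\exp\bigl(-n^\gamma-18n\abs{\mu}^2\bigr).
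  \]
  Then $\mathsf{P}^{\sP}\subseteq\mathsf{BPP}^{\mathcal{P}}$.
  In particular, if $\abs{\mu}\le n^{-1/2+o(1)}$, then failure probability
  $\exp(-n^\gamma)$ is enough for this conclusion.
\end{theorem}

\begin{proof}
  We may assume that $c$ and $1/\gamma$ are positive integers.
  Given $\bm{W}\in\{0,1\}^{k\times k}$ with $k$ large, take $n=k^{2/\gamma}$ and
  $K=\lceil23k\log_2n\rceil$.
  Changing the mean of the first row to $\mu'$ with $\abs{\mu'}\le2\abs{\mu}$ is
  a shift of squared norm at most $9n\abs{\mu}^2$.
  By~\eqref{eq:shift}, the oracle then errs with probability at most
  $e^{-n^\gamma/2}$.
  So $\mathcal{A}(\bm{X},s)=\mathcal{P}(\bm{X})$ is $(n^c,\theta,K)$-reliable
  for mean $\mu$, with $\theta=4^Ke^{-n^\gamma/2}=n^{-\omega(1)}$.
  Lemmas~\ref{lem:worst-case} and~\ref{lem:precision} now give $\Per(\bm{W})$ in
  randomized polynomial time.
  The last statement follows by applying the first with $\gamma/2$.
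\end{proof}

\section{Exact Computation from Estimates near Zeros}
\label{sec:zeros}

This section shows that a reliable procedure computes worst-case permanents.
Throughout, $\Lambda$ and $K$ are positive integers and $\mathcal{A}$ is
$(\Lambda,\theta,K)$-reliable for mean $\mu$.

\subsection{The Ratio of Two Permanents}

\begin{lemma}
  \label{lem:search}
  Let $R\ge1$ be an integer.
  Let the entries of $a$, $b$ and $\bm{Y}$ be independent with distribution
  $\mathcal{N}_\mu$, and put
  \[
    z^\star=\frac{\Per(b;\bm{Y})}{\Per(a;\bm{Y})}.
  \]
  With $O(K\Lambda^2)$ calls to $\mathcal{A}$, one can compute a number $z_K$
  such that
  \[
    \Pr\bigl(R^{-1}\le\abs{z^\star}\le R\text{ and }
      \abs{z_K-z^\star}\le R\,2^{-K}\bigr)
    \ge1-\frac{11}{R}-2601\,\theta K\Lambda^2R^4 .
  \]
\end{lemma}

\begin{proof}
  For $z\in\C$, define
  \[
    \bm{X}_z=\Bigl(\frac{b-za}{\sqrt{1+\abs{z}^2}}\,;\,\bm{Y}\Bigr).
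  \]
  For fixed $z$, the entries of $\bm{X}_z$ are independent.
  Those in the first row have distribution $\mathcal{N}_{\mu'}$ with
  $\mu'=\mu(1-z)/\sqrt{1+\abs{z}^2}$, and $\abs{\mu'}\le\sqrt2\abs{\mu}$.
  So Definition~\ref{def:reliable} applies to $\bm{X}_z$.
  By linearity in the first row,
  \begin{equation}
    \label{eq:line}
    \begin{split}
      (1+\abs{z}^2)\abs{\Per(\bm{X}_z)}^2
        &=\abs{\Per(a;\bm{Y})}^2\abs{z-z^\star}^2,\\
      \abs{h(\bm{X}_z)}&\le\abs{h(a;\bm{Y})}\,\abs{z-z^\star}.
    \end{split}
  \end{equation}

  Let $r_i=R\,2^{-i}$ and $s_i=3Rr_i$, and let
  $\Gamma_i=\frac{r_i}{2\Lambda}(\Z+\sqrt{-1}\,\Z)$.
  The algorithm starts with $z_0=0$.
  For $i=0,\dots,K-1$, it takes as $z_{i+1}$ a minimizer of
  \[
    (1+\abs{z}^2)\,\mathcal{A}(\bm{X}_z,s_i)
    \quad\text{over all } z\in\Gamma_i \text{ with } \abs{z-z_i}\le2r_i .
  \]

  The queries are adaptive, so we take a union bound over all potential queries.
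  Assign an independent seed of $\mathcal{A}$ to each pair $(i,z)$ with $i<K$,
  $z\in\Gamma_i$ and $\abs{z}\le4R$.
  Call the pair \emph{bad} if $\mathcal{A}(\bm{X}_z,s_i)$ is not a
  $\Lambda$-estimate and $\abs{h(\bm{X}_z)}\le Hs_i$.
  For each $i$ there are at most $(17\Lambda R/r_i)^2$ pairs.
  Since $s_i\ge2^{-K}$, each is bad with probability at most
  $9\theta R^2r_i^2$.
  The factors $r_i^2$ cancel, so a bad pair exists with probability at most
  $2601\,\theta K\Lambda^2R^4$.

  By Lemma~\ref{lem:ratio-mean} and Markov's inequality,
  $R^{-1}\le\abs{z^\star}\le R$ except with probability $10/R$.
  Since $\Ex\abs{h(a;\bm{Y})}\le1+\abs{\mu}\sqrt n=H$, we have
  $\abs{h(a;\bm{Y})}\le HR$ except with probability $1/R$.
  Assume that these bounds hold and that no pair is bad.
  We prove $\abs{z_i-z^\star}\le r_i$ by induction on $i$, the case $i=0$ being
  clear.

  Every point $z$ queried in round $i$ has $\abs{z-z^\star}\le3r_i$.
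  Hence $\abs{z}\le4R$, and $\abs{h(\bm{X}_z)}\le Hs_i$ by~\eqref{eq:line}.
  All the answers in this round are therefore $\Lambda$-estimates.
  A point $w\in\Gamma_i$ nearest to $z^\star$ satisfies
  $\abs{w-z^\star}\le r_i/(2\Lambda)$, so it is among the queried points.
  By~\eqref{eq:line} and the choice of $z_{i+1}$,
  \[
    \Lambda^{-1}\abs{z_{i+1}-z^\star}^2\le\Lambda\abs{w-z^\star}^2 .
  \]
  This gives $\abs{z_{i+1}-z^\star}\le r_i/2=r_{i+1}$.
\end{proof}

\subsection{The Permanent of a Worst-case Matrix}

We now extract a leading coefficient, as in~\cite{BDFH25}, using only ratios of
permanents.

\begin{lemma}
  \label{lem:worst-case}
  Suppose that $n\ge1000$, $1\le k<n$, $K=\lceil23k\log_2n\rceil$ and
  $\theta\Lambda^2k^{10}K\le10^{-19}$.
  There is a randomized algorithm with access to $\mathcal{A}$ that runs in time
  $\poly(n,\Lambda)$ and, for every $\bm{W}\in\{0,1\}^{k\times k}$, outputs
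  $\Per(\bm{W})$ with probability at least $9/10$.
\end{lemma}

\begin{proof}
  Set $R=1000k^2\le n^3$ and $\tau=n^{-5}$, and draw
  $\bm{X}\sim\mathcal{M}_{n,\mu}$.
  Let $\bm{X}^{(i)}$ be $\bm{X}$ without its first $i$ rows and columns.
  Let $\widehat{\bm{W}}$ be the $n\times n$ matrix with $\bm{W}$ in its upper
  left corner and zeros elsewhere.
  The polynomial $t\mapsto\Per(\bm{X}+t\widehat{\bm{W}})$ has degree at most
  $k$, and the coefficient of $t^k$ is $\Per(\bm{W})\Per(\bm{X}^{(k)})$.
  Taking the $k$-th finite difference gives
  \begin{equation}
    \label{eq:difference}
    D_{\bm{W}}\triangleq\sum_{\ell=0}^k(-1)^{k-\ell}\binom k\ell
      \frac{\Per(\bm{X}+\ell\tau\widehat{\bm{W}})}{\Per(\bm{X})}
    =k!\,\tau^k\Per(\bm{W})\,\frac{\Per(\bm{X}^{(k)})}{\Per(\bm{X})}.
  \end{equation}
  Hence $\Per(\bm{W})=D_{\bm{W}}/D_{\bm{I}}$, where $\bm{I}$ is the $k\times k$
  identity matrix.

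  We first bound $D_{\bm{I}}$ from below.
  Expand $\Per(\bm{X}^{(i-1)})$ along its first row.
  Up to the order of the columns, each minor is either $\bm{X}^{(i)}$ or
  $\bm{X}^{(i)}$ with one column replaced by an independent column.
  The minors are independent of the first row.
  Lemma~\ref{lem:ratio-mean}, applied to the transposes, gives
  \[
    \Ex\abs{\frac{\Per(\bm{X}^{(i-1)})}{\Per(\bm{X}^{(i)})}}
    \le5n(1+\abs{\mu})\le10n .
  \]
  Except with probability $10/n$, these ratios have modulus at most $n^3$ for
  all $i\in[k]$.
  In that case
  \begin{equation}
    \label{eq:DI}
    \abs{D_{\bm{I}}}\ge n^{-8k}.
  \end{equation}

  Next we approximate the terms of~\eqref{eq:difference}.
  The ratio for $\ell=0$ is $1$.
  For $\ell\in[k]$, pass from $\bm{X}$ to $\bm{X}+\ell\tau\widehat{\bm{W}}$ in
  $k$ steps, changing one row in each step.
  Suppose that a step replaces the row $b$ by $b'$, and let $\bm{Y}$ consist of
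  the other rows.
  Draw a fresh row $a$ with independent $\mathcal{N}_\mu$ entries.
  The step multiplies the permanent by
  \[
    \frac{\Per(b';\bm{Y})}{\Per(a;\bm{Y})}\cdot
    \left(\frac{\Per(b;\bm{Y})}{\Per(a;\bm{Y})}\right)^{-1},
  \]
  and we approximate both ratios by Lemma~\ref{lem:search}.
  For $\bm{W}$ and $\bm{I}$ together, this takes $4k^2$ applications of that
  lemma.
  In each of them, the input has the distribution required there, shifted by a
  fixed vector of norm at most $k^2\tau$.
  By~\eqref{eq:shift}, the probability that some application fails or
  that~\eqref{eq:DI} fails is at most
  \[
    4k^2\Bigl(\frac{11}{R}+2601\,\theta K\Lambda^2R^4+k^2\tau\Bigr)+\frac{10}{n}
    \le0.044+0.002+\frac{14}{n}<\frac1{10}.
  \]

  Assume that nothing fails.
  Each ratio then has modulus in $[R^{-1},R]$ and is known with relative error
  at most $\eps=R^22^{-K}\le1/(4k)$.
  A product of $2k$ such ratios or their reciprocals has modulus at most
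  $R^{2k}$, and is known with relative error at most
  $(1+2\eps)^{2k}-1\le8k\eps$.
  So we obtain approximations $\widetilde D_{\bm{W}}$ and
  $\widetilde D_{\bm{I}}$ with absolute error at most
  \[
    2^k\cdot8k\,R^{2k+2}\,2^{-K}\le n^{13k}\,2^{-K}\le n^{-10k}.
  \]
  Using~\eqref{eq:DI} and $\Per(\bm{W})\le n^k$, we get
  \[
    \abs{\frac{\widetilde D_{\bm{W}}}{\widetilde D_{\bm{I}}}-\Per(\bm{W})}
    \le\frac{(1+n^k)\,n^{-10k}}{n^{-8k}-n^{-10k}}\le4n^{-k}<\frac12 .
  \]
  The algorithm outputs the integer nearest to
  $\widetilde D_{\bm{W}}/\widetilde D_{\bm{I}}$.
\end{proof}

\section{Estimation of Submatrices with a Sampler}
\label{sec:sampler}

This section follows the reduction of Aaronson and Arkhipov~\cite{AA13}, with a
tall Gaussian block in place of a square one.
We need to keep two kinds of failure apart.
The network may be one on which the sampler is inaccurate, which is likely.
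On the other networks, a given submatrix is estimated wrongly with extremely
small probability.

\subsection{A Corner of a Haar-random Unitary}

Bounds of the following type are known~\cite{AA13,JM19}.
We include a short proof of the form we use.

\begin{lemma}
  \label{lem:corner}
  Suppose that $n\le M$ and $M+n\le m/2$.
  Let $\bm{Z}$ be the upper left $M\times n$ block of a Haar-random $m\times m$
  unitary.
  The total variation distance between $\sqrt m\,\bm{Z}$ and a standard Gaussian
  matrix is at most $\sqrt{2M^3n}/m$.
\end{lemma}

\begin{proof}
  Put $x=m-M-n$.
  The density of $\bm{Z}$ is proportional to $\det(\bm{I}-\bm{Z}^*\bm{Z})^x$ on
  the set of contractions~\cite{Col05}.
  For every real $x\ge0$, the integral of this function is~\cite{Hua63}
  \[
    \mathcal{I}(x)=\pi^{Mn}\prod_{i=0}^{M-1}\prod_{j=1}^n\frac1{x+i+j}.
  \]
  So $\bm{G}=\sqrt m\,\bm{Z}$ has density
  \begin{equation}
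    \label{eq:density}
    \varphi'(\bm{G})=\frac{\det(\bm{I}-\bm{G}^*\bm{G}/m)^x}
      {m^{Mn}\,\mathcal{I}(x)},
  \end{equation}
  while the Gaussian density is
  $\varphi(\bm{G})=\pi^{-Mn}e^{-\norm{\bm{G}}_F^2}$.
  Under $\varphi'$, we have $\Ex\norm{\bm{G}}_F^2=Mn$ and
  $\Ex\ln\det(\bm{I}-\bm{Z}^*\bm{Z})=\frac{d}{dx}\ln\mathcal{I}(x)$.
  The relative entropy of $\varphi'$ with respect to $\varphi$ is therefore
  \[
    \sum_{i,j}\Bigl(\ln\frac{x+i+j}{m}+\frac{i+j}{x+i+j}\Bigr)
    \le\sum_{i,j}\Bigl(\frac{i+j-M-n}{m}+\frac{i+j}{x}\Bigr)
    =\frac{Mn(M+n)^2}{2xm}.
  \]
  The equality holds because the average of $i+j$ is $(M+n)/2$.
  The right side is at most $4M^3n/m^2$, and Pinsker's inequality gives the
  lemma.
\end{proof}

A contraction $\bm{Z}\in\C^{M\times n}$ can be \emph{completed} to a random
unitary as follows.
Obtain $\bm{V}$ by Gram--Schmidt orthonormalization of the columns of an
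$(m-M)\times n$ standard Gaussian matrix.
Place $\bm{V}(\bm{I}-\bm{Z}^*\bm{Z})^{1/2}$ below $\bm{Z}$, append $m-n$
standard Gaussian columns, and orthonormalize them.
The Haar measure is invariant under unitary transformations of the last $m-M$
rows and of the last $m-n$ columns.
Hence, if $\bm{Z}$ is distributed as in Lemma~\ref{lem:corner}, its completion
is Haar-random.

\subsection{The Estimator}

\begin{lemma}
  \label{lem:submatrices}
  With the parameters in~\eqref{eq:parameters}, suppose that the sampler is
  $(\lambda,\eta)$-accurate with probability at least $\alpha$.
  There is an advised algorithm $\mathcal{B}(\bm{G},S;\omega)$ with seed
  $\omega$, and an event $\Omega$ determined by $(\bm{G},\omega)$, with the
  following property.
  If $\bm{G}$ is an $M\times n$ standard Gaussian matrix, then
  $\Pr(\Omega)\ge\alpha/2$, and for every fixed $n$-subset $S$ of $[M]$,
  \[
    \Pr\bigl(\Omega\text{ holds and }\mathcal{B}(\bm{G},S;\omega)
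      \text{ is not a $\Lambda$-estimate for }\bm{G}_S\bigr)=O(n\sqrt\eta).
  \]
\end{lemma}

\begin{proof}
  Put $\bm{Z}=\bm{G}/\sqrt m$.
  If $\norm{\bm{Z}}_F>1/2$, the algorithm outputs $0$.
  Otherwise it completes $\bm{Z}$ to a unitary and moves each row $i$ to
  position $\pi(i)$, where $\pi$ is a uniformly random permutation of $[m]$.
  Call the result $\bm{U}$.
  It does not depend on $S$, and
  \[
    p_{\bm{U}}(\pi(S))=m^{-n}\abs{\Per(\bm{G}_S)}^2 .
  \]
  The algorithm applies Theorem~\ref{thm:stockmeyer} with $\delta=\eta$ to count
  the random strings on which the sampler, given $\bm{U}$, outputs $\pi(S)$.
  This estimates $q_{\bm{U}}(\pi(S))$ within a factor $2$, and the output is
  $m^n$ times the estimate.

  Let $\Omega$ be the event that $\norm{\bm{Z}}_F\le1/2$, that
  $\varphi'(\bm{G})\ge\varphi(\bm{G})/2$, and that the sampler is
  $(\lambda,\eta)$-accurate on $\bm{U}$.
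  Write $\Pr'$ and $\Ex'$ for the experiment in which $\bm{G}$ has density
  $\varphi'$ and $\bm{U}$ is formed whatever the norm of $\bm{Z}$.
  Under $\Pr'$, the matrix $\bm{U}$ is Haar-random and independent of $\pi$.

  Let $\Delta$ be the total variation distance between $\varphi$ and $\varphi'$.
  We have $\Pr'(\norm{\bm{Z}}_F>1/2)\le4Mn/m$ and
  $\Pr(\varphi'<\varphi/2)\le2\Delta$.
  By Lemma~\ref{lem:corner} and~\eqref{eq:small},
  \[
    \Pr(\Omega)\ge\alpha-\frac{4Mn}{m}-3\Delta\ge\frac\alpha2 .
  \]

  On $\Omega$, the measure $\Pr$ is at most $2\Pr'$.
  Under $\Pr'$, the set $\pi(S)$ is a uniform $n$-subset of $[m]$ independent of
  $\bm{U}$.
  Therefore
  \[
    \Ex\bigl[\mathbf{1}_\Omega\,d_{\bm{U}}(\pi(S))\bigr]
    \le2\,\Ex'\bigl[\mathbf{1}_\Omega\,d_{\bm{U}}(\pi(S))\bigr]
    \le2\eta\binom mn^{-1}\le\frac{4\eta\,n!}{m^n},
  \]
  where the last step uses $m\ge n^2$.
  Markov's inequality and Theorem~\ref{thm:anti} give
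  \begin{align*}
    \Pr\Bigl(\Omega\text{ holds and }d_{\bm{U}}(\pi(S))>
      \frac{\sqrt\eta\,n!}{2\lambda m^n}\Bigr)&\le8\lambda\sqrt\eta,\\
    \Pr\bigl(\abs{\Per(\bm{G}_S)}^2\le\sqrt\eta\,n!\bigr)&\le Cn\sqrt\eta .
  \end{align*}
  Suppose that $\Omega$ holds and neither of these events occurs.
  At the outcome $\pi(S)$ we then have $d_{\bm{U}}\le p_{\bm{U}}/(2\lambda)$,
  and so $p_{\bm{U}}/(2\lambda)\le q_{\bm{U}}\le2\lambda\,p_{\bm{U}}$.
  The output is a $4\lambda$-estimate unless the approximate counting fails,
  which has probability at most $\eta$.
\end{proof}

\section{Planting Submatrices with Small Permanent}
\label{sec:planting}

For large $j$, the distribution $\mathcal{T}_j$ is far from Gaussian.
This section shows that a taller matrix containing a sample of $\mathcal{T}_j$
at a random position is nevertheless almost Gaussian.
The key fact is that different choices of rows give vectors $u(\bm{Y})$ that are
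rarely close to parallel.

\subsection{Symmetric Matrices with Zero Diagonal}

\begin{lemma}
  \label{lem:angle}
  Let $\bm{C}\neq0$ be a complex $n\times n$ matrix with
  $\bm{C}^{\mathsf T}=\bm{C}$ and zero diagonal.
  Let $u$ be a unit vector, $\bm{Q}=\bm{I}-uu^*$, and let $b$ be a standard
  Gaussian column vector.
  For every $T\ge1$,
  \[
    \Ex\min\Bigl(T,\frac{\norm{\bm{C}b}^2}{\norm{\bm{Q}\bm{C}b}^2}\Bigr)
    \le3+87\,n\ln^2T .
  \]
\end{lemma}

\begin{proof}
  We may assume $\norm{\bm{C}}_F=1$ and $T>1$.
  We first show that $\bm{E}=\bm{Q}\bm{C}$ cannot be small.
  We have $\bm{C}=uu^*\bm{C}+\bm{E}$, and by transposition
  $\bm{C}=\bm{C}\bar uu^{\mathsf T}+\bm{E}^{\mathsf T}$.
  Substituting the second identity into the first gives
  \[
    \bm{C}=c\,uu^{\mathsf T}+\bm{E}',\qquad
    c=u^*\bm{C}\bar u,\qquad
    \bm{E}'=uu^*\bm{E}^{\mathsf T}+\bm{E}.
  \]
  The diagonal of $\bm{C}$ vanishes, so
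  \[
    \abs{c}=\sum_p\abs{c\,u_p^2}=\sum_p\abs{\bm{E}'_{pp}}
    \le\sqrt n\,\norm{\bm{E}'}_F .
  \]
  Since $\norm{\bm{E}'}_F\le2\norm{\bm{E}}_F$, it follows that
  $1\le\abs{c}+\norm{\bm{E}'}_F\le4\sqrt n\,\norm{\bm{E}}_F$.
  That is,
  \begin{equation}
    \label{eq:rank-one}
    \norm{\bm{Q}\bm{C}}_F^2\ge\frac1{16n}.
  \end{equation}

  If $\norm{\bm{D}}_F=1$, then $\norm{\bm{D}b}^2$ is distributed as
  $\sum_iw_i\abs{g_i}^2$, where $w_i\ge0$, $\sum_iw_i=1$, and the $g_i$ are
  independent with distribution $\mathcal{N}_0$.
  By convexity, $\Ex e^{\norm{\bm{D}b}^2/2}\le2$.
  For $x>0$ we also have
  $\Ex e^{-\norm{\bm{D}b}^2/x}=\prod_i(1+w_i/x)^{-1}\le x$.
  Markov's inequality gives
  \[
    \Pr\bigl(\norm{\bm{D}b}^2>2\ln T\bigr)\le\frac2T,\qquad
    \Pr\bigl(\norm{\bm{D}b}^2\le x\bigr)\le ex .
  \]
  Apply the first bound to $\bm{C}$ and the second to
  $\bm{Q}\bm{C}/\norm{\bm{Q}\bm{C}}_F$.
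  By~\eqref{eq:rank-one}, for $t\ge1$,
  \[
    \Pr\Bigl(\frac{\norm{\bm{C}b}^2}{\norm{\bm{Q}\bm{C}b}^2}>t\Bigr)
    \le\frac2T+\frac{32e\,n\ln T}{t}.
  \]
  The expectation in the lemma is at most $1$ plus the integral of this bound
  over $[1,T]$, and $32e<87$.
\end{proof}

\subsection{Planting One Matrix}

A \emph{block} $\bm{B}$ is an $(N+2n-2)\times n$ matrix whose rows are named
$a_1,\dots,a_N$ and $y_{r,0},y_{r,1}$ for $r\in[n-1]$.
For $\sigma\in\{0,1\}^{n-1}$, let $\bm{Y}_\sigma$ have the rows
$y_{1,\sigma_1},\dots,y_{n-1,\sigma_{n-1}}$.
A \emph{position} is a pair $\xi=(i,\sigma)$ with $i\in[N]$, and it selects the
submatrix $\bm{B}_\xi=(a_i;\bm{Y}_\sigma)$.

To \emph{plant} a matrix $\bm{X}$, choose a uniformly random position $\xi$, set
$\bm{B}_\xi=\bm{X}$, and fill the other rows with independent $\mathcal{N}_0$
entries.
Suppose that $\bm{X}\sim\mathcal{T}_j$.
Then $(\bm{B},\xi)$ has density $f_j(\bm{B}_\xi)$ with respect to a standard
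Gaussian block and an independent uniform position.
The block alone has density
\[
  F_j(\bm{B})=\Ex_\xi\,f_j(\bm{B}_\xi).
\]

\begin{lemma}
  \label{lem:planting}
  Suppose that $K\ge1$, $4^K\le2^{n-1}$ and $0\le j\le K$.
  For a standard Gaussian block $\bm{B}$,
  \[
    \Ex\,F_j(\bm{B})^2\le1+\frac{200\,nK^2}{N}.
  \]
\end{lemma}

\begin{proof}
  The left side is the average of $\Ex[f_j(\bm{B}_\xi)f_j(\bm{B}_{\xi'})]$ over
  independent positions $\xi=(i,\sigma)$ and $\xi'=(i',\sigma')$.
  Condition on all the rows $y_{r,0},y_{r,1}$.
  If $i\ne i'$, the two factors are conditionally independent with mean $1$, so
  the term equals $1$.

  Now let $i=i'$, which has probability $1/N$.
  Then $h(\bm{B}_\xi)$ and $h(\bm{B}_{\xi'})$ are jointly complex Gaussian.
  Their covariance matrix has eigenvalues $1\pm\rho$, where
  $\rho=\abs{u(\bm{Y}_\sigma)^*u(\bm{Y}_{\sigma'})}$.
  With $T=4^j$, the conditional expectation of the product is
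  \begin{equation}
    \label{eq:pair}
    \frac{T^2}{\prod_{\pm}\bigl(1+(T-1)(1\pm\rho)\bigr)}
    =\frac{T^2}{T^2-(T-1)^2\rho^2}
    \le\min\Bigl(T,\frac1{1-\rho^2}\Bigr).
  \end{equation}
  The case $\sigma=\sigma'$ has probability $2^{1-n}$, so it contributes at most
  $2^{1-n}T\le1$ to the average of~\eqref{eq:pair}.

  If $\sigma\ne\sigma'$, choose $r$ with $\sigma_r\ne\sigma'_r$ and let
  $b=y_{r,\sigma'_r}^{\mathsf T}$.
  This row does not occur in $\bm{Y}_\sigma$.
  Let $\bm{Y}'$ consist of the other $n-2$ rows of $\bm{Y}_{\sigma'}$.
  Expanding along the row $b^{\mathsf T}$ gives
  $v(\bm{Y}_{\sigma'})=\bm{C}b$, where $\bm{C}_{pp}=0$ and, for $p\ne q$, the
  entry $\bm{C}_{pq}$ is the permanent of $\bm{Y}'$ without columns $p$ and $q$.
  The matrix $\bm{C}$ is symmetric and almost surely non-zero.
  With $u=u(\bm{Y}_\sigma)$ and $\bm{Q}=\bm{I}-uu^*$, we have
  \[
    1-\rho^2=\frac{\norm{\bm{Q}\bm{C}b}^2}{\norm{\bm{C}b}^2},
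  \]
  and $b$ is independent of $(\bm{C},u)$.
  By Lemma~\ref{lem:angle}, the expectation of~\eqref{eq:pair} is at most
  $3+87n(K\ln4)^2$.
  Altogether,
  \[
    \Ex\,F_j(\bm{B})^2\le1+\frac{4+87n(K\ln4)^2}{N}\le1+\frac{200\,nK^2}{N}.
    \qedhere
  \]
\end{proof}

\subsection{Planting Many Matrices}

\begin{lemma}
  \label{lem:all-correct}
  Under the assumptions of Lemma~\ref{lem:submatrices}, there is an advised
  algorithm with the following property.
  For every $0\le j\le K$, given independent
  $\bm{X}_1,\dots,\bm{X}_L\sim\mathcal{T}_j$, it outputs $\Lambda$-estimates for
  all of them with probability at least $\alpha/4$.
\end{lemma}

\begin{proof}
  Plant each $\bm{X}_\ell$ independently in a block $\bm{B}^\ell$, at a position
  $\xi_\ell$.
  Stack the blocks to form an $M\times n$ matrix $\bm{G}$, and let
  $S_\ell\subseteq[M]$ be the set of rows holding $\bm{X}_\ell$.
  Draw a single seed $\omega$, and output $\mathcal{B}(\bm{G},S_\ell;\omega)$
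  for $\ell\in[L]$.

  Write $\Pr_{\mathrm{pl}}$ for this experiment.
  Write $\Pr$ and $\Ex$ for the experiment in which $\bm{G}$ is standard
  Gaussian and independent of the positions and of $\omega$.
  Under $\Pr_{\mathrm{pl}}$, the pair $(\bm{G},\omega)$ has density
  $\prod_\ell F_j(\bm{B}^\ell)$ with respect to $\Pr$.
  By Lemma~\ref{lem:planting} and~\eqref{eq:small},
  \[
    \Ex\prod_{\ell=1}^LF_j(\bm{B}^\ell)^2
    \le\Bigl(1+\frac{200\,nK^2}{N}\Bigr)^L=1+o(\alpha^2).
  \]
  So~\eqref{eq:change} gives
  $\Pr_{\mathrm{pl}}(\Omega)\ge\alpha/2-o(\alpha)$.

  Let $\mathcal{E}_\ell$ be the event that $\Omega$ holds and the $\ell$-th
  output is not a $\Lambda$-estimate for $\bm{G}_{S_\ell}$.
  By Lemma~\ref{lem:submatrices}, $\Pr(\mathcal{E}_\ell)=O(n\sqrt\eta)$.
  This event depends only on $(\bm{G},\omega,\xi_\ell)$.
  Under $\Pr_{\mathrm{pl}}$, this triple has density
  \[
    f_j(\bm{B}^\ell_{\xi_\ell})\prod_{\ell'\ne\ell}F_j(\bm{B}^{\ell'}),
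  \]
  whose second moment is at most $2\cdot4^K$.
  By~\eqref{eq:change} and~\eqref{eq:small},
  \[
    \sum_{\ell=1}^L\Pr_{\mathrm{pl}}(\mathcal{E}_\ell)
    =O\bigl(L\,2^K\sqrt n\,\eta^{1/4}\bigr)=o(\alpha).
  \]
  All the outputs are therefore correct with probability at least
  $\alpha/2-o(\alpha)\ge\alpha/4$.
\end{proof}

\section{Amplification of the Success Probability}
\label{sec:amplification}

We now pass from many instances with a small success probability to one instance
with a large success probability.
As in direct product theorems~\cite{GNW11,IJKW10}, the input is placed among
instances whose answers are part of the advice, and these instances serve as a
test.
The outputs in Lemma~\ref{lem:all-correct} lie in a grid
$2^{-r}\Z\cap[0,2^r]$ with $r=\poly(n)$, and we assume the same below.

\begin{lemma}
  \label{lem:direct-product}
  Let $\mathcal{D}$ be a distribution on $n\times n$ matrices, and let
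  $L\le\poly(n)$.
  Suppose that an advised algorithm $\mathcal{C}$, given independent
  $\bm{X}_1,\dots,\bm{X}_L\sim\mathcal{D}$, outputs $\Lambda$-estimates for all
  of them with probability $p>0$.
  Then some advised algorithm, given $\bm{X}\sim\mathcal{D}$, outputs a
  $\Lambda$-estimate except with probability $9/(Lp^2)$.
\end{lemma}

\begin{proof}
  For $0\le\ell\le L$, let $\mathcal{G}_\ell$ be the event that the first $\ell$
  outputs of $\mathcal{C}$ are correct.
  For $\ell\in[L]$, define
  \[
    w_\ell(\bm{X})=\Pr(\mathcal{G}_L\mid\bm{X}_\ell=\bm{X}),\qquad
    e_\ell(\bm{X})=\Pr(\mathcal{G}_{\ell-1}\setminus\mathcal{G}_\ell
      \mid\bm{X}_\ell=\bm{X}).
  \]
  The variable $w_\ell(\bm{X}_\ell)-p$ is the orthogonal projection of
  $\mathbf{1}_{\mathcal{G}_L}$ onto the mean-zero functions of $\bm{X}_\ell$.
  These subspaces are mutually orthogonal, so $\sum_\ell\Var(w_\ell)\le1$.
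  The events $\mathcal{G}_{\ell-1}\setminus\mathcal{G}_\ell$ are disjoint, so
  $\sum_\ell\Ex e_\ell\le1$.
  Fix $\ell$ with $\Var(w_\ell)+\Ex e_\ell\le2/L$.

  Call $\bm{X}$ \emph{typical} if $w_\ell(\bm{X})\ge p/2$ and
  $e_\ell(\bm{X})\le p/4$.
  By the inequalities of Chebyshev and Markov,
  \[
    \Pr(\bm{X}\text{ is not typical})
    \le\frac{4\Var(w_\ell)}{p^2}+\frac{4\,\Ex e_\ell}{p}\le\frac{8}{Lp^2}.
  \]

  On input $\bm{X}$, the new algorithm makes $16L$ independent trials.
  In each trial it runs $\mathcal{C}$ with $\bm{X}_\ell=\bm{X}$, taking the
  other inputs and the seed of $\mathcal{C}$ from its own seed.
  For each of the other inputs, the seed also lists the smallest and the largest
  grid point that is a $\Lambda$-estimate, or states that there is none.
  The algorithm can therefore test whether $\mathcal{G}_{\ell-1}$ holds.
  It keeps the $\ell$-th output of each trial that passes the test, and returns
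  a median of the kept values.

  Score a trial $+1$ if $\mathcal{G}_\ell$ holds, $-1$ if
  $\mathcal{G}_{\ell-1}\setminus\mathcal{G}_\ell$ holds, and $0$ otherwise.
  For a fixed typical $\bm{X}$, the scores are independent, with mean at least
  $w_\ell(\bm{X})-e_\ell(\bm{X})\ge p/4$ and variance at most $1$.
  By Chebyshev's inequality, their sum is positive except with probability
  $1/(Lp^2)$.
  In that case more than half of the kept values are $\Lambda$-estimates for
  $\bm{X}$.
  The $\Lambda$-estimates form an interval, so the median is one of them.
\end{proof}

\section{Finite Precision}
\label{sec:precision}

It remains to remove the real numbers from the reductions.
No continuity of the sampler or of the oracle is assumed.

\begin{lemma}
  \label{lem:precision}
  The algorithms for $\Per(\bm{W})$ in the proofs of Theorems~\ref{thm:main}
  and~\ref{thm:mean} can be run in polynomial time on seeds truncated to
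  polynomially many digits.
  For every $\bm{W}$, this changes the output with probability $o(1)$.
\end{lemma}

\begin{proof}
  Grid points and estimates are rational and of polynomial length, so all
  operations on them can be carried out exactly.
  Real numbers affect a run in only two ways: through the truncated matrices
  given to the sampler or the oracle, and through the test
  $\norm{\bm{Z}}_F\le1/2$.

  Whatever answers it receives, the algorithm of Lemma~\ref{lem:search} queries
  only grid points with $\abs{z}\le\sum_i2r_i\le4R$.
  So there are $2^{\poly(n)}$ potential queries, each defined without reference
  to any answer.
  Fix one of them.
  The matrix $\bm{X}_z$ is a shifted standard Gaussian matrix, and its Lebesgue
  density is at most $1$.
  In Theorem~\ref{thm:main}, each trial plants it together with $L-1$ samples of
  some $\mathcal{T}_j$, so the resulting $\bm{G}$ has Lebesgue density at most
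  $4^{KL}$.
  By~\eqref{eq:density}, $\varphi'\ge2^{-\poly(n)}$ wherever
  $\norm{\bm{Z}}_F\le1/2$.
  On this event, the law of $\bm{U}$ is therefore at most $2^{\poly(n)}$ times
  the Haar measure.

  It follows that, for every $P\ge1$, each of the following events has
  probability at most $2^{\poly(n)-P}$:
  \begin{itemize}
  \item a real coordinate of a matrix given to the sampler or the oracle is
    within $2^{-P}$ of a point where its truncation changes;
  \item $\norm{\bm{Z}}_F$ is within $2^{-P}$ of $1/2$;
  \item a random matrix entry used for this query has modulus greater than
    $2^P$;
  \item a vector normalized in a Gram--Schmidt step has norm less than $2^{-P}$.
  \end{itemize}
  If $P$ is a large enough polynomial, then with probability $1-o(1)$ none of
  these events occurs for any potential query.

  The remaining operations are arithmetic operations, normalizations, and the
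  square root of $\bm{I}-\bm{Z}^*\bm{Z}$, whose spectrum lies in $[3/4,1]$.
  Outside the listed events, their results can be computed to within $2^{-P}$ in
  time $\poly(n,P)$ from $\poly(n,P)$ digits of the seed.
  The finite-precision run then makes the same queries as the ideal run and
  produces the same output.
  Finally, in Theorem~\ref{thm:mean} the seed consists of Gaussian variables,
  whose truncations can be sampled in polynomial time with exponentially small
  error.
\end{proof}

\end{document}
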